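\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amscd,enumitem}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\R{{\mathcal R}}
\def\X{{\mathcal X}}
\def\bF{{\mathbf F}}
\def\t{\widetilde}
\def\ov{\overline}
\def\Gal{{\rm Gal}}
\def\Rat{{\rm Rat}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The dynamical Mordell--Lang conjecture for $(\C\P^1)^n$]{The dynamical Mordell--Lang conjecture for endomorphisms of $(\C\P^1)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\dots,F_n$ be rational functions of one complex variable, $x_1,\dots,x_n$ points of $\C\P^1$, and $V$ a subvariety of $(\C\P^1)^n$. We prove that the integers $k\geq 0$ for which $(F_1^{\circ k}(x_1),\dots,F_n^{\circ k}(x_n))$ lies on $V$ form a union of a finite set and finitely many arithmetic progressions. This establishes the dynamical Mordell--Lang conjecture for all endomorphisms of $(\C\P^1)^n$. The proof rests on the existence of primes modulo which all non-periodic critical points of $F_1,\dots,F_n$ remain non-periodic. We also obtain uniform bounds for the number of isolated returns, and determine when orbits of general rational functions satisfy an algebraic relation infinitely often.
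\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be an endomorphism of a complex quasi-projective variety $X$. For a point $x\in X$ and a Zariski closed set $V\subseteq X$, the {\it return set} is
$$\R(\Phi,x,V)=\{k\geq 0\mid \Phi^{\circ k}(x)\in V\}.$$
We call a set of non-negative integers {\it eventually periodic} if it is a union of a finite set and finitely many progressions $\{a+bk\mid k\geq 0\}$, $b\geq 1$. The {\it dynamical Mordell--Lang conjecture} (\cite{gt}, \cite{book}) predicts that every return set is eventually periodic. For linear maps this is the Skolem--Mahler--Lech theorem. The conjecture is also known for \'etale maps (\cite{bell}, \cite{bgt}), and for polynomial endomorphisms of the affine plane over $\ov\Q$ (\cite{xie}).

This paper deals with {\it split} endomorphisms of $(\C\P^1)^n$, that is, with maps
$$\bF=(F_1,\dots,F_n):\ (z_1,\dots,z_n)\rightarrow (F_1(z_1),\dots,F_n(z_n)),$$
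where $F_1,\dots,F_n$ are non-constant rational functions. Their periodic subvarieties were described by Medvedev and Scanlon (\cite{ms}) and by Pakovich (\cite{ic}), and for general rational functions the description was made completely explicit in \cite{pak}. The conjecture asserts that these subvarieties account for every algebraic relation that holds infinitely often between the sequences $F_i^{\circ k}(x_i)$.

For polynomials $F_i$, the conjecture was proved when $V$ is a line (\cite{gtz}, \cite{gtz2}) and, over $\ov\Q$, when $V$ is a curve (\cite{xie}). For rational $F_i$, it was proved under restrictions on the critical orbits (\cite{case}, \cite{six}). Without such restrictions, return sets containing no progression are known to be extremely sparse (\cite{gap}). Recently, Xie, Yang, and Zheng settled the case of the product of an affine curve and a projective curve over $\ov\Q$ (\cite{xyz}); see also \cite{zh} for recent work on split maps. Here we prove the conjecture with no restrictions on $n$, on $V$, or on the functions.

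\begin{theorem}\label{t1}
Let $\Phi$ be an endomorphism of $(\C\P^1)^n$, $n\geq 1$. Then for every point $x$ and every Zariski closed subset $V$ of $(\C\P^1)^n$ the set $\R(\Phi,x,V)$ is eventually periodic.
\end{theorem}

It has been known since \cite{case} that the $p$-adic method of Skolem applies to a split map, provided that there is a prime $p$ modulo which none of the orbits of $x_1,\dots,x_n$ ends in a cycle containing a critical point. The difficulty is to find such a prime. Benedetto, Ghioca, Hutz, Kurlberg, Scanlon, and Tucker did this over number fields in case $F_1,\dots,F_n$ have altogether at most one critical point with an infinite orbit (\cite{six}). Bell and Zhong obtained a $p$-adic interpolation for one orbit of one arbitrary rational function (\cite{bz}). We show that suitable primes always exist. Below, a tilde denotes reduction modulo $p$.

\begin{theorem}\label{t2}
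Let $F_1,\dots,F_n$ be non-constant rational functions, and $x_1,\dots,x_n$ points such that the $F_i$-orbit of $x_i$ contains no periodic critical point of $F_i$. Let $K\subset \C$ be a finitely generated field over which these functions, their critical points, and the points $x_i$ are defined, and let $R\subset K$ be a finitely generated ring. Then for every $p$ in a set of primes of positive density there is an embedding $K\rightarrow \Q_p$, taking $R$ into $\Z_p$, such that for each $i$ the function $F_i$ has good reduction, $p>\deg F_i$, and the following conditions hold.
\begin{enumerate}[label=\roman*)]
\item If $c$ is a non-periodic critical point of $F_i$, then $\t c$ is not periodic for $\t F_i$.
\item The cycle in which the $\t F_i$-orbit of $\t x_i$ ends contains no critical point of $\t F_i$.
\end{enumerate}
\end{theorem}

From Theorem \ref{t2} we deduce the conjecture for a class of maps that contains both split maps and \'etale endomorphisms of smooth varieties.

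\begin{theorem}\label{t3}
Let $X$ be a quasi-projective variety of pure dimension, $\pi$ a smooth morphism, and $\bF$ a split endomorphism such that the diagram
$$
\begin{CD}
X @>\Phi>> X \\
@V \pi VV @VV \pi V\\
(\C\P^1)^n @>\bF>> (\C\P^1)^n
\end{CD}
$$
commutes. Assume that the maps between fibers of $\pi$ induced by $\Phi$ are \'etale. Then all return sets of $\Phi$ are eventually periodic.
\end{theorem}

In particular, the conjecture holds for every surjective endomorphism of a product of smooth projective curves (Corollary \ref{curves}).

The primes provided by Theorem \ref{t2} can be chosen independently of $V$, and in the absence of periodic critical points they can be chosen independently of $x$ as well. This leads to uniform bounds. Let us say that $V\subseteq(\C\P^1)^n$ is {\it defined in degree $D$} if it is the set of common zeros of forms having degree $D$ in each of the $n$ pairs of homogeneous coordinates.

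\begin{theorem}\label{t4}
Let $\bF=(F_1,\dots,F_n)$ be a split endomorphism, $x\in (\C\P^1)^n$, and $D\geq 1$. Then there is a number $M$ such that, for every $V$ defined in degree $D$, the set $\R(\bF,x,V)$ is a union of at most $M$ integers and at most $M$ progressions with difference at most $M$.

If none of the $F_i$ has a periodic critical point, then for every finitely generated field $K\subset \C$ one value of $M$ serves for all points $x$ defined over extensions of $K$ of degree at most $D$.
\end{theorem}

For example, if an orbit of a split endomorphism is Zariski dense, then the number of its points on a hypersurface is bounded in terms of the degree of the hypersurface.

Combining Theorem \ref{t1} with the results of \cite{ms} and \cite{pak}, we obtain an explicit criterion for general elements of the variety $\Rat_m$ of rational functions of degree $m$.

\begin{theorem}\label{t5}
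There exist non-empty Zariski open sets $U_m\subset \Rat_m$, $m\geq 4$, with the following property. Let $F_1,\dots,F_n\in\bigcup_{m\geq 4}U_m$, and let $x_i$, $1\leq i\leq n$, be a point with infinite $F_i$-orbit. Then the orbit of $(x_1,\dots,x_n)$ under $(F_1,\dots,F_n)$ has infinite intersection with some hypersurface if and only if there are indices $i\neq j$ and a M\"obius transformation $\alpha$ such that
$$F_j=\alpha\circ F_i\circ \alpha^{-1}$$
and the $F_j$-orbits of $x_j$ and $\alpha(x_i)$ intersect.
\end{theorem}

Let us outline the proof of Theorem \ref{t2}. Suppose that some $\sigma\in \Gal(\ov K/K)$ fixes no $N$th preimage of any non-periodic critical point $c$. By the Chebotarev theorem, $\sigma$ acts on these preimages as a Frobenius element for many primes $p$. For such $p$ the point $\t c$ has no $N$th preimage in $\P^1(\F_p)$, and hence is not periodic. This use of the Chebotarev theorem comes from \cite{case} and \cite{six}. In \cite{six}, the element $\sigma$ is obtained from an auxiliary prime modulo which the points in question are already known to be non-periodic.

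Our new observation is that for {\it critical} points nothing has to be known about their orbits modulo the auxiliary prime $\ell$. If $c$ happens to be periodic modulo $\ell$, then its cycle is $\ell$-adically attracting. The backward orbits of $c$ that follow this cycle therefore generate ramified extensions of Kummer type, and are moved by inertia. All other backward orbits are moved by every positive power of the Frobenius element. A suitable high power of the Frobenius element, multiplied by an element of inertia, moves backward orbits of both kinds for all critical points at once. Kummer extensions arising from local backward orbits have appeared before, for other purposes, in \cite{ing} and \cite{ahpw}.

In the second section we construct the element $\sigma$, and in the third we prove Theorem \ref{t2}. The fourth section contains the proofs of the remaining theorems. In the fifth section we collect examples showing the role of the assumptions and the limits of the method.

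\section{Backward orbits of critical points over local fields}

\subsection{Good reduction}\label{good}
Let $p$ be a prime. We normalize the absolute value on $\ov\Q_p$ by $|p|=1/p$, and write $z\rightarrow \t z$ for the reduction map $\P^1(\ov\Q_p)\rightarrow \P^1(\ov\F_p)$. A function $F\in \Q_p(z)$ of degree $m\geq 1$ has {\it good reduction} if it is given by two binary forms of degree $m$ over $\Z_p$ whose resultant is a unit. Reducing these forms, we get a function $\t F\in \F_p(z)$ of degree $m$.

The following facts are standard (see \cite{sil}, Chapter 2). The reduction of $F(z)$ is $\t F(\t z)$, the iterates of $F$ have good reduction, and for every $a$ the reduction map takes $F^{-1}\{a\}$ onto $\t F^{-1}\{\t a\}$. If in addition $p>m$, then all multiplicities of $\t F$ are prime to $p$. Moreover, in this case the critical points of both $F$ and $\t F$ are the zeros of the Jacobian of the defining forms, so that the reduction map takes the set of critical points of $F$ onto that of $\t F$.

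\subsection{Backward orbits along an attracting cycle}
A {\it backward orbit} of a point $a$ is a sequence $z_0=a,z_1,z_2,\dots$ with $F(z_{k+1})=z_k$. We say that a field automorphism {\it fixes} a backward orbit if it fixes each of its terms. In the rest of this section the residue characteristic is denoted by $\ell$.

\begin{lemma}\label{l1}
Let $F\in \Q_\ell(z)$ have good reduction, and let $\sigma\in\Gal(\ov\Q_\ell/\Q_\ell)$ act on $\ov\F_\ell$ by $y\rightarrow y^q$, where $q>1$ is a power of $\ell$. If $\sigma$ fixes a backward orbit $(z_k)$ of a point $a$, then $\t a$ is periodic for $\t F$, and $\t z_{kr}=\t a$ for all $k\geq 0$, where $r$ is the period of $\t a$.
\end{lemma}

\begin{proof}
All the points $\t z_k$ belong to the finite set $\P^1(\F_q)$. Hence, for every $k$ there are $j>i\geq k$ with $\t z_i=\t z_j$. The point $\t z_i$ is then periodic, and so is its forward image $\t z_k$. Thus, all the $\t z_k$ lie on one cycle, which contains $\t a$. As $\t F^{\circ r}$ is the identity on this cycle, $\t z_{kr}=\t F^{\circ kr}(\t z_{kr})=\t a$.
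\end{proof}

The next lemma says that a backward orbit of a critical point that follows such a cycle is, up to a small error, a tower of radicals.

\begin{lemma}\label{l2}
Let $F\in \Q_\ell(z)$ have good reduction and degree less than $\ell$. Let $c\in \P^1(\Q_\ell)$ be a non-periodic critical point of $F$ such that $\t c$ is periodic of period $r$. Then there exist an integer $e\geq 2$ prime to $\ell$, a finite extension $E$ of $\Q_\ell$, and a finite set
$$W\subset\{w\in E\mid 0<|w|<1\}$$
with the following property. For every backward orbit $(z_k)$ of $c$ such that $\t z_{kr}=\t c$, $k\geq 0$, there are $w\in W$ and elements $y_s$, $s\geq 1$, of the field generated over $E$ by this backward orbit satisfying
\begin{equation}\label{root}
\left|y_s^{e^s}/w-1\right|<1.
\end{equation}
\end{lemma}

\begin{proof}
Conjugating $F$ by an element of ${\rm PGL}_2(\Z_\ell)$, we may assume that $\t c=0$. Then in the disk $|z|<1$ of $\ov\Q_\ell$ the function $G=F^{\circ r}$ is the sum of a series
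$$G(z)=a_0+a_1z+a_2z^2+\dots,\qquad a_j\in \Z_\ell.$$
Let $e$ be the multiplicity of $\t G$ at zero, so that $|a_e|=1$ and $|a_j|\leq 1/\ell$ for $j<e$. Since $e$ is the product of the multiplicities of $\t F$ along the cycle of $\t c$, it is prime to $\ell$. Since $\t c$ is a critical point, $e\geq 2$.

By the Hensel lemma, $G$ has a fixed point in $\ell\Z_\ell$. After a translation this fixed point is zero, that is, $a_0=0$. As $c$ is not periodic, in the new coordinate $0<|c|<1$.

Comparing the terms of the series, we see that
\begin{equation}\label{in}
|G(z)|\leq |z|/\ell\qquad \text{if}\quad |z|^{e-1}\leq 1/\ell,
\end{equation}
while
\begin{equation}\label{out}
\left|\frac{G(z)}{a_ez^e}-1\right|<1\qquad \text{if}\quad 1/\ell<|z|^{e-1}<1.
\end{equation}
Fix $k_0$ with $\ell^{-k_0}<|c|$, and $\beta\in\ov\Q_\ell$ with $\beta^{e-1}=a_e$. Set
$$W=\{\beta z\mid G^{\circ k_0}(z)=c,\ |z|<1\},\qquad E=\Q_\ell(\beta,W).$$
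Since $G(0)=0$ and $c\neq 0$, the elements of $W$ are non-zero.

Let $(z_k)$ be a backward orbit as in the statement. If $|z_{kr}|^{e-1}\leq 1/\ell$, then applying \eqref{in} $k$ times we get $|c|\leq \ell^{-k}$, whence $k<k_0$. Therefore, \eqref{out} applies to all points $z_{kr}$ with $k\geq k_0$. For the numbers $y_s=\beta z_{(k_0+s)r}$, $s\geq 0$, this gives
$$\left|y_s/y_{s+1}^e-1\right|<1.$$
Since the set $\{u\mid |u-1|<1\}$ is a multiplicative group, \eqref{root} holds for $w=y_0\in W$.
\end{proof}

\subsection{An automorphism without fixed preimages}

\begin{theorem}\label{local}
Let $(F_j,a_j)$, $1\leq j\leq t$, be pairs consisting of a function $F_j\in \Q_\ell(z)$ with good reduction and of degree less than $\ell$, and a point $a_j\in \P^1(\Q_\ell)$. Assume that for each $j$ either $\t a_j$ is not periodic for $\t F_j$, or $a_j$ is a non-periodic critical point of $F_j$. Then there exist $\sigma\in \Gal(\ov\Q_\ell/\Q_\ell)$ and $N\geq 1$ such that $\sigma$ has no fixed points in the sets
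$$(F_j^{\circ N})^{-1}\{a_j\},\qquad 1\leq j\leq t.$$
\end{theorem}

\begin{proof}
Let $J$ be the set of indices for which $\t a_j$ is periodic. For $j\in J$, let $e_j$, $E_j$, $W_j$ be given by Lemma \ref{l2}. Take a finite extension $E$ of $\Q_\ell$ containing all the $E_j$, a uniformizer $\varpi$ of $E$, and the valuation $v$ with $v(\varpi)=1$. Choose $s\geq 1$ so large that
\begin{equation}\label{val}
0<v(w)<e_j^s,\qquad w\in W_j,\quad j\in J,
\end{equation}
and set $m=\prod_{j\in J}e_j^s$. This number is prime to $\ell$.

Let $\F_q$ be a finite extension of the residue field of $E$ containing all solutions of the equations $y^m=u$, where $u$ runs over this residue field. Let $E'$ be the unramified extension of $E$ with residue field $\F_q$. Then $E'$ contains a primitive $m$th root of unity $\zeta$. If $\Pi^m=\varpi$, the extension $E'(\Pi)/E'$ is cyclic of degree $m$ and totally ramified, and so is linearly disjoint from the maximal unramified extension of $E'$. Consequently, there is $\sigma\in \Gal(\ov\Q_\ell/E')$ that acts on $\ov\F_\ell$ by $y\rightarrow y^q$ and satisfies
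$$\sigma(\Pi)=\zeta\,\Pi.$$

We claim that $\sigma$ fixes no backward orbit of $a_j$ under $F_j$. Assume the contrary. By Lemma \ref{l1}, we have $j\in J$, and the backward orbit satisfies the condition of Lemma \ref{l2}. Hence, there are $w\in W_j$ and $y\in\ov\Q_\ell$ such that
$$\sigma(y)=y,\qquad \left|y^{e_j^s}/w-1\right|<1.$$
Write $w=u\varpi^{v(w)}$, where $u$ is a unit of $E$, and set
$$h=v(w)\,m/e_j^s,\qquad \eta=y/\Pi^{h}.$$
Then $\eta$ is a unit, and $\t\eta^{\,e_j^s}=\t u$. As $e_j^s$ divides $m$, the choice of $\F_q$ implies that $\t\eta\in \F_q$. Thus, $\sigma(\eta)$ and $\eta$ have the same reduction. On the other hand, $\sigma(\eta)=\zeta^{-h}\eta$. Here $0<h<m$ by \eqref{val}, and $\t\zeta$ has order $m$ because $m$ is prime to $\ell$. This contradiction proves the claim.

For a given $j$, the sets of fixed points of $\sigma$ in $(F_j^{\circ k})^{-1}\{a_j\}$, $k\geq 0$, are finite, and $F_j$ maps each of them into the preceding one. If all of them were non-empty, K\"onig's lemma would provide a backward orbit fixed by $\sigma$. Therefore, they are empty for all large $k$, and the theorem follows.
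\end{proof}

\section{Critical points modulo primes}

\subsection{Embeddings of finitely generated fields}
We need a version of the embedding theorem of Lech and Cassels (see \cite{cas}) in which the Frobenius element is prescribed. The argument is of a standard kind.

\begin{lemma}\label{emb}
Let $K$ be a finitely generated field of characteristic zero, $R\subset K$ a finitely generated ring, $\sigma\in \Gal(\ov K/K)$, and $\Omega\subset \ov K$ a finite, possibly empty, set containing no fixed points of $\sigma$. Then for every $p$ in a set of primes of positive density there is an embedding $\iota:\ov K\rightarrow\ov\Q_p$ such that $\iota(K)\subseteq \Q_p$, $\iota(R)\subseteq \Z_p$, and no element of $\iota(\Omega)$ reduces to a point of $\P^1(\F_p)$.
\end{lemma}

\begin{proof}
Let $t=(t_1,\dots,t_d)$ be a transcendence basis of $K$, and $L\subset\ov K$ a finite Galois extension of $\Q(t)$ containing $K$ and $\Omega$. Denote its Galois group by $\Gamma$, and regard $\sigma$ as an element of $\Gamma$. Choose a primitive element $\theta$ of $L$ whose minimal polynomial $H(t,z)$ is monic in $z$ and has coefficients in $\Z[t]$. For a suitable non-zero multiple $\Delta\in \Z[t]$ of the discriminant of $H$, the ring
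$$B=A[\theta],\qquad\text{where}\quad A=\Z[t,1/\Delta],$$
contains $R$, all conjugates of $\theta$, and the elements $\omega$ and $(\sigma(\omega)-\omega)^{-1}$ for $\omega\in\Omega$. In particular, $\Gamma$ acts on $B$.

By the Hilbert irreducibility theorem, there is $t^0\in \Z^d$ such that $\Delta(t^0)\neq 0$ and $H(t^0,z)$ is irreducible over $\Q$. The specialization $t\rightarrow t^0$ maps $B$ to the number field $L_0=\Q[z]/(H(t^0,z))$. The group $\Gamma$ acts on $L_0$, and the action is faithful since the conjugates of $\theta$ remain distinct. Thus, $L_0/\Q$ is a Galois extension with group $\Gamma$. By the Chebotarev theorem, the primes $p\nmid\Delta(t^0)$ lying under a prime of $L_0$ with Frobenius element $\sigma$ have positive density. For each such $p$ we obtain a homomorphism $\rho:B\rightarrow \ov\F_p$ with
\begin{equation}\label{frob}
\rho(\sigma(b))=\rho(b)^p,\qquad b\in B.
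\end{equation}

As $\Z_p$ is uncountable, there is $t'\in \Z_p^d$ congruent to $t^0$ modulo $p$ whose coordinates are algebraically independent over $\Q$. The substitution $t\rightarrow t'$ embeds $A$ into $\Z_p$. Since $\rho(\theta)$ is a simple root of the reduction of $H(t',z)$, the Hensel lemma shows that this embedding has a unique extension $\iota$ to $B$ that lifts $\rho$. Its values lie in the maximal unramified extension of $\Q_p$. Let ${\rm Fr}$ be the Frobenius automorphism of this extension. By \eqref{frob}, the maps $\iota\circ\sigma$ and ${\rm Fr}\circ\iota$ have the same reduction. Since they agree on $A$, they coincide.

The element $\iota(\theta)$ is a root of $H(t',z)$, so $\iota$ extends to an embedding of $L$, and then of $\ov K$. Since $\sigma$ is trivial on $K$, we have $\iota(K)\subseteq\Q_p$ and $\iota(R)\subseteq \Z_p$. Finally, for $\omega\in\Omega$ the element $\rho(\omega)^p-\rho(\omega)=\rho(\sigma(\omega)-\omega)$ is non-zero, whence $\rho(\omega)\notin\F_p$.
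\end{proof}

\subsection{Passing from one prime to another}

\begin{proof}[Proof of Theorem \ref{t2}]
For each $i$, let $C_i$ be the union of the cycles of $F_i$ that contain a critical point. Let $S_i$ be the union of $F_i^{-1}(C_i)\setminus C_i$ and the set of non-periodic critical points of $F_i$. Then
\begin{equation}\label{sets}
F_i^{-1}(C_i)\subseteq C_i\cup S_i,
\end{equation}
and $C_i\cup S_i$ contains all critical points of $F_i$.

Enlarging $K$ and $R$ only strengthens the conclusion. So, we may assume that the points of $C_i\cup S_i$ are defined over $K$. We adjoin to $R$ the coefficients of forms defining the $F_i$, the inverses of their resultants, and the numbers $1/(\deg F_i)!$. After this, any embedding $K\rightarrow\Q_p$ taking $R$ into $\Z_p$ gives the $F_i$ good reduction and forces $p>\deg F_i$. In the same way, given a finite set $T\subset \P^1(K)$, we can force the reduction map to be injective on $T$, by adjoining to $R$ the finite points of $T$ and the inverses of their non-zero differences. We do this for the sets $C_i\cup S_i$.

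First, we apply Lemma \ref{emb} with $\Omega=\emptyset$, and fix a prime $\ell$ and an embedding $\ov K\rightarrow \ov\Q_\ell$ provided by it. The reduction of a point of $F_i^{-1}(C_i)\setminus C_i$ lies outside the invariant set $\t C_i$ and is mapped into this set, so it is not periodic. Therefore, the pairs $(F_i,a)$, $a\in S_i$, $1\leq i\leq n$, satisfy the assumptions of Theorem \ref{local}. Restricting the resulting automorphism to $\ov K$, we find $\sigma\in\Gal(\ov K/K)$ and $N\geq 1$ such that $\sigma$ has no fixed points in the set
$$\Omega=\bigcup_{i=1}^n(F_i^{\circ N})^{-1}(S_i).$$
In particular, $\infty\notin\Omega$. The prime $\ell$ plays no further role.

By assumption, $F_i^{\circ N}(x_i)\notin C_i$. We enlarge $R$ once more, so that this remains true after reduction, and apply Lemma \ref{emb} to $\sigma$ and $\Omega$. For each prime $p$ and embedding obtained in this way, the set $(\t F_i^{\circ N})^{-1}(\t S_i)$ consists of reductions of points of $\Omega$, and hence is disjoint from $\P^1(\F_p)$. In other words,
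\begin{equation}\label{miss}
\t F_i^{\circ N}\big(\P^1(\F_p)\big)\cap \t S_i=\emptyset,\qquad 1\leq i\leq n.
\end{equation}
Since every periodic point of $\t F_i$ in $\P^1(\F_p)$ belongs to $\t F_i^{\circ N}(\P^1(\F_p))$, this proves i).

Further, \eqref{miss} shows that $\t F_i^{\circ k}(\t x_i)\notin \t S_i$ for all $k\geq N$. We also know that $\t F_i^{\circ N}(\t x_i)\notin \t C_i$, and \eqref{sets} implies that $\t F_i^{-1}(\t C_i)\subseteq \t C_i\cup\t S_i$. By induction, $\t F_i^{\circ k}(\t x_i)\notin \t C_i\cup \t S_i$ for all $k\geq N$. As this set contains all critical points of $\t F_i$, we obtain ii).
\end{proof}

Condition i) has the following consequence for the totality of periodic points.

\begin{corollary}
For any extension to $\ov K$ of an embedding provided by Theorem \ref{t2}, all non-zero multipliers of all cycles of $F_1,\dots,F_n$ in $\P^1(\ov K)$ are $p$-adic units.
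\end{corollary}

\begin{proof}
If the multiplier of a cycle of $F_i$ is not a unit, then some point $z$ of this cycle has the same reduction as a critical point $c$. By i), the point $c$ is periodic, say of period $r$. Moving $c$ to zero by an element of ${\rm PGL}_2(\Z_p)$, we have $|F_i^{\circ r}(y)|\leq |y|^2$ for $|y|<1$. Since $z$ is periodic, $z=c$, and the multiplier is zero.
\end{proof}

\section{Return sets}

\subsection{Interpolation of iterates}
Let $E$ be a finite extension of $\Q_p$, with ring of integers $\O$ and uniformizer $\varpi$. For $u=(u_1,\dots,u_d)$, we denote by $\O\langle u\rangle$ and $E\langle u\rangle$ the rings of power series over $\O$ and $E$ whose coefficients tend to zero. The norm $\|h\|$ of such a series is the largest absolute value of its coefficients. We use the following two results.

\begin{theorem}[Strassmann, see \cite{casb}, Chapter 4]\label{str}
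Let $h=\sum_j h_jk^j$ be a non-zero series in $E\langle k\rangle$, and $J$ an integer such that $|h_j|<\|h\|$ for all $j>J$. Then $h$ has at most $J$ zeros in $\O$. \qed
\end{theorem}

\begin{theorem}[Poonen \cite{poo}]\label{poo}
Let $g\in \O\langle u\rangle^d$ satisfy $g(u)\equiv u \pmod{p^2}$. Then there is $\Theta\in \O\langle u,k\rangle^d$ such that $\Theta(u,k)=g^{\circ k}(u)$ for all integers $k\geq 0$. \qed
\end{theorem}

The next lemma is the usual way of applying Theorem \ref{poo} (cf. \cite{bgt}).

\begin{lemma}\label{arc}
Let $\X$ be a smooth scheme over $\O$ of relative dimension $d$, and $\Phi$ its endomorphism. Let $\xi\in \X(\O/\varpi)$ be a periodic point such that $\Phi$ is \'etale at every point of its cycle. Then the set $D_\xi$ of points of $\X(\O)$ reducing to $\xi$ can be identified with $\O^d$ in such a way that:
\begin{enumerate}[label=\roman*)]
\item every function on $\X$ regular at $\xi$ is given on $D_\xi$ by a series in $\O\langle u\rangle$,
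\item for every sufficiently divisible $b\geq 1$ there is $\Theta\in\O\langle u,k\rangle^d$ such that $\Phi^{\circ bk}(u)=\Theta(u,k)$ for all $u\in D_\xi$ and $k\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The completed local ring of $\X$ at $\xi$ is $\O[[t_1,\dots,t_d]]$, and the coordinates $t$ identify $D_\xi$ with $(\varpi\O)^d$. Setting $t=\varpi u$, we get i).

If $r$ is the period of $\xi$, then $\Phi^{\circ r}$ is given by series $\phi(t)\in \O[[t]]^d$ with $\phi(0)\in(\varpi \O)^d$ and with linear part invertible over $\O$. Hence, $g(u)=\varpi^{-1}\phi(\varpi u)$ belongs to $\O\langle u\rangle^d$ and is congruent modulo $\varpi$ to an invertible affine map. As the residue field is finite, some iterate of $g$ is congruent to $u$ modulo $\varpi$. Furthermore, if a map is congruent to $u$ modulo $\varpi^j$, $j\geq 1$, then its $p$th iterate is congruent to $u$ modulo $\varpi^{j+1}$. Thus, all sufficiently divisible iterates of $g$ satisfy the assumption of Theorem \ref{poo}.
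\end{proof}

\subsection{Proof of Theorem \ref{t3} and Theorem \ref{t1}}
We will repeatedly use the following remark. If for some $a\geq 0$ and $b\geq 1$ all the sets
\begin{equation}\label{shift}
\R(\Phi^{\circ b},\Phi^{\circ j}(x),V),\qquad a\leq j<a+b,
\end{equation}
are eventually periodic, then so is $\R(\Phi,x,V)$.

\begin{proof}[Proof of Theorem \ref{t3}]
We argue by induction on $n\geq 0$. Write $\pi=(\pi_1,\dots,\pi_n)$ and $x_i=\pi_i(x)$. Assume first that some $x_i$ is preperiodic, say $F_n^{\circ (a+b)}(x_n)=F_n^{\circ a}(x_n)$. For $j\geq a$, the variety $\pi_n^{-1}\{F_n^{\circ j}(x_n)\}$ contains $\Phi^{\circ j}(x)$, is mapped to itself by $\Phi^{\circ b}$, and is smooth over $(\C\P^1)^{n-1}$. So, the induction assumption applies to the sets \eqref{shift}.

Assume now that no $x_i$ is preperiodic. Let $Z$ be the set of $y\in X$ such that $\pi_i(y)$ is a critical point of $F_i$ for some $i$. Outside $Z$, a tangent vector annihilated by $d\Phi$ is annihilated by $d\pi$. It is therefore tangent to a fiber, and so is zero. Thus, $\Phi$ is \'etale outside $Z$.

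Choose a finitely generated ring $R\subset \C$ over which $X$, $V$, $\Phi$, $\pi$, $\bF$, the point $x$, and the critical points of the $F_i$ all have models. Denote the model of $X$ by $\X$, and let $\mathcal Z\subset \X$ be the union of the preimages under the $\pi_i$ of the sections given by the critical points of the $F_i$. After inverting a non-zero element of $R$, we may assume that $\X$ is smooth over $R$, that the diagram commutes over $R$, and that $\Phi$ is \'etale outside $\mathcal Z$. For the last property, note that the set of points of $\X\setminus \mathcal Z$ where $\Phi$ is not \'etale is constructible and does not meet the generic fiber.

Apply Theorem \ref{t2} to $R$ and its field of fractions, and extend scalars to $\Z_p$. As $\X(\F_p)$ is finite, the orbit of $\t x$ ends in a cycle. The map $\pi_i$ takes this cycle onto the cycle in which the orbit of $\t x_i$ ends. Hence, by condition ii) of Theorem \ref{t2}, it does not meet $\mathcal Z$, and Lemma \ref{arc} applies to each of its points.

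Take $a$ such that the reduction of $\Phi^{\circ a}(x)$ lies on the cycle, and $b$ suitable in Lemma \ref{arc} for all points of the cycle. Let $j\geq a$, let $\xi$ be the reduction of $\Phi^{\circ j}(x)$, and let $u\in\Z_p^d$ be the coordinates of $\Phi^{\circ j}(x)$ in $D_\xi$. If $P$ is one of the equations defining the model of $V$ near $\xi$, then
$$P\big(\Phi^{\circ (j+bk)}(x)\big)=P(\Theta(u,k))$$
is a series in $\Z_p\langle k\rangle$. By Theorem \ref{str}, it either vanishes identically or has finitely many zeros. Consequently, each of the sets \eqref{shift} is finite or consists of all $k\geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For split endomorphisms, this is Theorem \ref{t3} with $\pi$ equal to the identity. Let $\Phi$ be arbitrary. Distinct fibers of a morphism $(\C\P^1)^n\rightarrow\C\P^1$ are disjoint, so its multidegree $(d_1,\dots,d_n)$ satisfies $d_id_j=0$ for $i\neq j$. Thus, such a morphism depends on at most one coordinate, and
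\begin{equation}\label{form}
\Phi(z)=\big(G_1(z_{\tau(1)}),\dots,G_n(z_{\tau(n)})\big)
\end{equation}
for some self-map $\tau$ of $\{1,\dots,n\}$ and some, possibly constant, rational functions $G_i$. Passing to an iterate, we may assume that $\tau\circ\tau=\tau$.

Let $I$ be the image of $\tau$, let $\pi_I$ be the projection on the coordinates in $I$, and set $\mathbf G=(G_i)_{i\in I}$. Then $\pi_I\circ\Phi=\mathbf G\circ\pi_I$, and $\Phi=\Psi\circ\pi_I$ for a morphism $\Psi$. Therefore, for $y=\mathbf G(\pi_I(x))$, the conditions
$$\Phi^{\circ(k+2)}(x)\in V\qquad\text{and}\qquad \mathbf G^{\circ k}(y)\in\Psi^{-1}(V)$$
are equivalent. Replacing the constant components of $\mathbf G$ by the identity does not change the orbit of $y$ and makes $\mathbf G$ split.
\end{proof}

\begin{corollary}\label{curves}
All return sets of a surjective endomorphism $\Phi$ of a product of smooth irreducible projective curves are eventually periodic.
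\end{corollary}

\begin{proof}
Write the product as $(\C\P^1)^n\times Y$, where $Y$ is a product of curves of positive genus. Since $Y$ contains no rational curves, $\Phi(z,y)=(\Phi_y(z),\Psi(y))$ for a surjective endomorphism $\Psi$ of $Y$. A surjective endomorphism of a smooth projective variety of non-negative Kodaira dimension is finite and \'etale (see \cite{fuj}), and this applies to $\Psi$. It follows that some $\Phi_y$ is surjective.

The multidegrees of the coordinates of $\Phi_y$ do not depend on $y$. Hence, all the $\Phi_y$ have the form \eqref{form}, with the same permutation $\tau$ and with functions $G_i$ of the same positive degrees $m_i$. As $Y$ is projective and $\Rat_{m_i}$ is affine, these functions do not depend on $y$. Thus, an iterate of $\Phi$ is the product of a split map and an \'etale map, and Theorem \ref{t3} applies.
\end{proof}

\subsection{Uniform bounds}
The following lemma goes back to Denef and van den Dries (\cite{dd}).

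\begin{lemma}\label{unif}
For every $h\in E\langle u,k\rangle$ there is a number $J$ such that for each $u\in \O^d$ the function $k\rightarrow h(u,k)$ either vanishes identically or has at most $J$ zeros in $\O$.
\end{lemma}

\begin{proof}
Write $h=\sum_j h_j(u)k^j$. The ring $E\langle u\rangle$ is Noetherian and its ideals are closed (see \cite{bgr}, Section 5.2). So, the ideal generated by all the $h_j$ is generated by $h_0,\dots,h_s$ for some $s$. By the open mapping theorem, there is a constant $C$ such that
$$h_j=\sum_{i=0}^s g_{j,i}h_i,\qquad \|g_{j,i}\|\leq C\|h_j\|,$$
for suitable $g_{j,i}\in E\langle u\rangle$. Choose $J$ such that $C\|h_j\|<1$ for $j>J$. For a given $u$, either all the $h_j(u)$ vanish, or $|h_j(u)|<\max_{i\leq s}|h_i(u)|$ for all $j>J$. In the second case we apply Theorem \ref{str}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We prove both statements together. In each case we first find a finite extension $E$ of some $\Q_p$ and a model of $\bF$ over $E$ with good reduction such that the following holds. Every point $x$ under consideration is defined over a field $L$ embedded in $E$, compatibly with this model, and the orbit of $\t x$ ends in a cycle along which $\bF$ is \'etale.

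For the first statement, passing to the sets \eqref{shift} we may assume that every preperiodic coordinate $x_i$ is fixed, and then replace the corresponding $F_i$ by the identity. Now Theorem \ref{t2} applies to $x$, and we take $E=\Q_p$.

For the second statement, we enlarge $K$ so that the $F_i$ and their critical points are defined over it, and apply Theorem \ref{t2} to any points $x_i\in\P^1(K)$. By condition i), no cycle of $\t F_i$ contains a critical point. Let $E$ be the compositum of the finitely many extensions of $\Q_p$ of degree at most $D$. Then the embedding $K\rightarrow \Q_p$ extends to an embedding $L\rightarrow E$ whenever $[L:K]\leq D$.

Let $\Xi$ be the finite set of periodic points of $\t\bF$ over the residue field of $E$ along whose cycles $\bF$ is \'etale. Choose $b$ that is suitable in Lemma \ref{arc} for all $\xi\in\Xi$ and exceeds the number of points of $(\P^1)^n$ over this field. For $b\leq j<2b$, the point $\bF^{\circ j}(x)$ lies in some $D_\xi$, $\xi\in\Xi$.

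Let $P_v$ be the form of degree $D$ in each pair of coordinates with the vector of coefficients $v$. Dehomogenizing it in an affine chart containing $\xi$, we obtain a series
$$h_\xi(u,v,k)=P_v(\Theta(u,k))\in \O\langle u,v,k\rangle,$$
which depends neither on $x$ nor on $V$. Let $J$ be a bound given by Lemma \ref{unif} for all the $h_\xi$, $\xi\in \Xi$, with $(u,v)$ as the parameter.

Now let $V$ be defined in degree $D$. Expanding the coefficients of its equations in a basis of $\C$ over $L$, we see that the $L$-points of $V$ are the common zeros of a family of forms $P_v$ with coefficients in $L$. After embedding $L$ in $E$ and rescaling, these coefficients lie in $\O$. For each $j$, $b\leq j<2b$, either all these forms vanish at all points $\bF^{\circ(j+bk)}(x)$, $k\geq 0$, or one of them vanishes for at most $J$ values of $k$. Thus, $\R(\bF,x,V)$ consists of at most $b$ progressions with difference $b$ and at most $b(J+1)$ further integers.
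\end{proof}

\subsection{Orbits of general rational functions}
A rational function of degree at least two is called {\it special} if it is a Latt\`es map or is conjugate to $z^{\pm m}$ or to $\pm T_m$, where $T_m$ is the Chebyshev polynomial. Iterates of a non-special function are non-special. We denote by $\pi_{i,j}$ the projection of $(\C\P^1)^n$ on the coordinates $i$ and $j$.

\begin{theorem}[\cite{ms}, Section 2; see also \cite{gny}]\label{dis}
Let $F_1,\dots,F_n$, $n\geq 2$, be non-special rational functions of degree at least two, and $W$ an irreducible subvariety of $(\C\P^1)^n$ with $(F_1,\dots,F_n)(W)=W$. Then $W$ is a component of $\bigcap_{i<j}\pi_{i,j}^{-1}(\pi_{i,j}(W))$. \qed
\end{theorem}

\begin{corollary}\label{pairs}
Let $F_1,\dots,F_n$ be non-special rational functions of degree at least two, and $x_i$ a point with infinite $F_i$-orbit, $1\leq i\leq n$. If the orbit of $x=(x_1,\dots,x_n)$ has infinite intersection with a hypersurface, then for some $i\neq j$ and $a\geq 0$ the point $(F_i^{\circ a}(x_i),F_j^{\circ a}(x_j))$ lies on an irreducible $(F_i,F_j)$-periodic curve that is neither vertical nor horizontal.
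\end{corollary}

\begin{proof}
The assumptions force $n\geq 2$. By Theorem \ref{t1}, the return set to the hypersurface contains a progression. Hence, the orbit is covered by finitely many points and finitely many images of the hypersurface, and its Zariski closure $Z$ is a proper subset of $(\C\P^1)^n$. The decreasing sequence of closed sets $\bF^{\circ a}(Z)$ stabilizes, and $\bF$ permutes the components of the limit set. Therefore, some point $\bF^{\circ a}(x)$ lies on a proper irreducible periodic subvariety $W$.

By Theorem \ref{dis} applied to an iterate of $\bF$, some $\pi_{i,j}(W)$ is a proper subvariety of $(\C\P^1)^2$. It is irreducible and periodic. Neither of its projections to $\C\P^1$ is a point, since $x_i$ and $x_j$ have infinite orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
By Theorem 1.6 of \cite{pak} and its proof, for each $m\geq 4$ there is a non-empty Zariski open set $U_m\subset\Rat_m$, consisting of non-special functions, with the following property. If $F_i,F_j\in U_m$ and $C$ is an irreducible $(F_i,F_j)$-periodic curve, neither vertical nor horizontal, then $F_j=\alpha\circ F_i\circ\alpha^{-1}$ for a M\"obius transformation $\alpha$, and $C$ is given by one of the equations
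\begin{equation}\label{graphs}
z_j=F_j^{\circ s}(\alpha(z_i)),\qquad \alpha(z_i)=F_j^{\circ s}(z_j),\qquad s\geq 0.
\end{equation}

Assume that the orbit has infinite intersection with a hypersurface, and let $C$ be the curve provided by Corollary \ref{pairs}. If $r$ is its period, then the induced self-map of $C$ has degree $(\deg F_i)^r=(\deg F_j)^r$. So, $F_i$ and $F_j$ belong to the same $U_m$. Substituting the point $(F_i^{\circ a}(x_i),F_j^{\circ a}(x_j))$ into \eqref{graphs}, we see that the $F_j$-orbits of $x_j$ and $\alpha(x_i)$ intersect.

Conversely, if $F_j=\alpha\circ F_i\circ\alpha^{-1}$ and $F_j^{\circ a}(x_j)=F_j^{\circ b}(\alpha(x_i))$, then the whole orbit lies on the hypersurface $F_j^{\circ a}(z_j)=F_j^{\circ b}(\alpha(z_i))$.
\end{proof}

\section{Examples and limits of the method}

The density of the set of primes in Theorem \ref{t2} can be arbitrarily small. Indeed, let $q$ be an odd prime and $F=z^q+1$. The critical point $0$ has an infinite orbit. However, if $p\not\equiv 1\pmod q$, then $\t F$ permutes $\F_p$, and $0$ is periodic modulo $p$. Thus, the primes satisfying condition i) have upper density at most $1/(q-1)$.

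The function $F=z^3+1$ also shows that in Theorem \ref{local} neither a Frobenius element nor an element of inertia is enough by itself. Let $\ell>3$ be a prime with $\ell\equiv 2\pmod 3$, and $\zeta$ a primitive cube root of unity. Any lift $\sigma$ of the automorphism $y\rightarrow y^\ell$ of $\ov\F_\ell$ inverts $\zeta$. If $\sigma$ fixes $z\neq 1$, it permutes the three preimages $\zeta^jw$ of $z$ by a rule of the form $j\rightarrow b-j \pmod 3$, and so fixes one of them. It also fixes the only preimage of $1$. Hence, $\sigma$ fixes a backward orbit of $0$.

On the other hand, consider any backward orbit of $0$ with $z_1=-\zeta$. The reductions of the points $z_k$, $k\geq 1$, lie outside $\F_\ell$, so the numbers $z_k-1$ are units. Their cube roots generate unramified extensions, and therefore this backward orbit is fixed by the whole inertia group.

The assumption that the points are critical cannot be removed from Theorem \ref{local}. If $\t a$ lies on a cycle without critical points, then by the Hensel lemma $a$ has a backward orbit in $\P^1(\Q_\ell)$, and every element of the Galois group fixes it. For instance, this happens for $F=z^2$ and $a=1+\ell$ with $\ell$ odd. Our argument does not decide whether an arbitrary finite set of non-periodic points remains non-periodic modulo infinitely many primes.

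In the second part of Theorem \ref{t4}, the number $M$ must depend on the degree of the field of definition of $x$. To see this, it is enough to take $n=1$, a periodic point $x$ of large period, and $V=\{x\}$.

Finally, the proof of Theorem \ref{t1} uses in an essential way that the ramification of a split map is governed by finitely many points of $\C\P^1$. For an arbitrary endomorphism of a variety of higher dimension this is no longer so. The heuristics of \cite{six} suggest that in large dimension the cycle in which a given orbit ends modulo $p$ typically meets the ramification locus for all but finitely many $p$. The general dynamical Mordell--Lang conjecture therefore appears to require a different method.

\end{document}
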